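\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{xcolor}
\usepackage[colorlinks,linkcolor=blue!50!black,citecolor=blue!50!black,urlcolor=blue!50!black]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\mom}{\mathfrak{p}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
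\DeclareMathOperator{\Ric}{Ric}

\numberwithin{equation}{section}

\begin{document}

\title[Positive energy for Freund--Rubin vacua and branes]{Positive energy for Freund--Rubin vacua and branes without supersymmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Freund--Rubin vacua $AdS_{p+2}\times S^q$ solve the Einstein equations coupled to a $q$-form, and are linearly stable whether or not the theory is supersymmetric. We prove that they satisfy a positive energy theorem for all $p,q\geq2$. The initial data need not be spin, symmetric or maximal. Among maximal data, only the vacuum has zero energy.

We first prove a sharp inequality between the mass, charge and momentum of a $p$-brane, in every dimension and for every dilaton coupling. This is the energy bound whose existence was left open by Gibbons, Horowitz and Townsend. The proof descends along possibly singular marginally trapped hypersurfaces until the form is dual to a vector field, where the conformal reduction for the X-ADM mass applies. The positive energy theorem then follows by planting the given data in the throat of an extremal brane.
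\end{abstract}

\maketitle

\section{Introduction}
A positive energy theorem says that a vacuum is a ground state: no initial data with the same asymptotics and reasonable matter have less energy. For Minkowski space this is due to Schoen and Yau \cite{SY79,SY81} and to Witten \cite{Witten81}. Its Riemannian form is now known in every dimension without a spin assumption, by the work of Brendle and Wang \cite{BW}. In the presence of an electric field the ground states are extremal black holes, and the corresponding statement is the mass--charge inequality of Gibbons and Hull \cite{GH}. McCormick \cite{McC} recently removed the spin assumption from the Riemannian mass--charge inequality, using a conformal reduction for the X-ADM mass of Mantegazza and Oronzio \cite{MO}. See also \cite{Oronzio,Raulot}, and \cite{OpenAI} for a Penrose inequality with charge.

Gravity coupled to a $q$-form similarly has extremal solutions that extend along $p$ directions, called $p$-branes. Near the horizon of a brane without dilaton, the geometry is the Freund--Rubin vacuum $AdS_{p+2}\times S^q$ \cite{FR}. Energy bounds for these backgrounds have come from Witten's argument, and hence from supersymmetry \cite{GHT,GHW,GMT}. Gibbons, Horowitz and Townsend \cite{GHT} found that this argument gives the expected bound for a brane precisely when the field theory belongs to a supergravity theory, and they left the other cases open. DeWolfe, Freedman, Gubser, Horowitz and Mitra \cite{DFGHM} later showed that all the vacua $AdS_{p+2}\times S^q$ are linearly stable. They also pointed out that the positive mass theorem for the corresponding branes had never been proved.

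In this article we prove the nonlinear statements, for the branes and for the vacua, without spinors. Initial data for a $q$-form field consist of a magnetic $q$-form $F$ and an electric $(q-1)$-form $B$. As for asymptotically hyperbolic manifolds, the energy of data asymptotic to $\Hy^{p+1}\times S^q$ is a vector $(\cE_0,\dots,\cE_{p+1})$. Our main theorem, with the decay conditions postponed to Section \ref{sec-setup}, is the following.

\begin{introthm}[Theorems \ref{thm-FR} and \ref{thm-rigid}]\label{thm-intro1}
Let $p,q\geq2$, and let $(M,g,K,F,B)$ be asymptotically Freund--Rubin initial data satisfying the dominant energy condition. Then
\begin{equation*}
\cE_0\geq\big(\cE_1^2+\dots+\cE_{p+1}^2\big)^{1/2}.
\end{equation*}
If $\tr K=0$ and $\cE_0=0$, then the data are the static slice $\Hy^{p+1}\times S^q$ of the vacuum.
\end{introthm}

\begin{rem}
The compact part of $M$ has arbitrary topology, and the fields depend arbitrarily on the sphere. The theorem includes the non-supersymmetric vacua $AdS_4\times S^{23}$ and $AdS_{23}\times S^4$ that motivated \cite{DFGHM}. We use $dF=0$ but not the Gauss law for $B$, so Chern--Simons terms that alter only the latter are allowed.
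\end{rem}

We deduce Theorem \ref{thm-intro1} from an inequality for manifolds asymptotic to $\R^{q+1}\times T^p$. Here we also allow a dilaton with coupling $a\in\R$, and charged sources. Let $\m$ be the mass and $\mom$ the momentum along the torus, both per unit volume of the torus, and let $Q$ be the flux of $F$ through $S^q$.

\begin{introthm}[Theorem \ref{thm-brane}]\label{thm-intro2}
Let $p\geq1$ and $q\geq2$. Let $(M,g,K,\phi,F)$ be complete initial data with an end asymptotic to $\R^{q+1}\times T^p$, and suppose the projection of this end to $T^p$ extends to $M$. If the energy condition \eqref{eq-EC} holds, then
\begin{equation*}
\m\geq2\lambda|Q|+|\mom|,\qquad\text{where}\quad\lambda^{-2}=a^2+\frac{(p+1)(q-1)}{p+q}.
\end{equation*}
\end{introthm}

\begin{rem}
The extremal branes \eqref{eq-extremal} give equality. The other ends of $M$ are arbitrary. Some topological hypothesis is necessary, because Kaluza--Klein bubbles can have negative mass \cite{BH}. For $F=0$, positive mass theorems with such ends were proved by Dai \cite{Dai} for spin manifolds, and by Chen, Liu, Shi and Zhu \cite{CLSZ} up to dimension $7$.
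\end{rem}

\begin{rem}
We do not classify the cases of equality in Theorem \ref{thm-intro2}, or in Theorem \ref{thm-intro1} when $\tr K\neq0$. For $p=1$ we prove Theorem \ref{thm-intro1} only for maximal data. Our decay rate is faster than the Breitenlohner--Freedman rate, so it excludes the mode at that threshold, which exists for odd $q$ \cite{DFGHM}.
\end{rem}

To prove Theorem \ref{thm-intro2}, we remove the directions of the torus one at a time in the manner of Schoen and Yau, using marginally trapped hypersurfaces as in \cite{EHLS}. The form $F$ restricts to each hypersurface, and the Jacobi field becomes part of a new dilaton. The constant $\lambda$ does not change in this process, and the momentum is absorbed into the mass. After $p$ steps, $F$ is dual to a vector field and we can use the argument of \cite{McC}. We send singular sets to infinity, an idea taken from \cite{HSY,BHHSZ,BW}; see also \cite{BiZhu,WWX}. Here this must be done with no loss in the constant, which we arrange by measuring completeness in an auxiliary conformal metric.

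To prove Theorem \ref{thm-intro1}, we insert a large piece of the data, together with its time reversal, into the throat of an extremal brane. Negative energy would then lead to a violation of Theorem \ref{thm-intro2}. For asymptotically hyperbolic manifolds, insertion into a cusp was used by Andersson, Cai and Galloway \cite{ACG}, and gluing two copies by Chru\'sciel and Delay \cite{CD}. We obtain rigidity from static potentials, as in \cite{HJM}.

\section{Setup and definitions}\label{sec-setup}
Throughout, $M$ is a connected oriented manifold without boundary, of dimension $n=p+q+1$ with $q\geq2$, and all fields are smooth. We set
\begin{equation*}
k=q+1,\qquad c_n=\frac{4(n-1)}{n-2},\qquad s=\frac{4(q-1)}{n-2}.
\end{equation*}
We fix a non-increasing cutoff function $\xi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Positive constants $c$ and $C$ may change from line to line.

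For a metric $g$ and a symmetric $2$-tensor $K$, let
\begin{equation*}
\pi=K-(\tr K)g,\qquad 2\mu=R(g)+(\tr K)^2-|K|^2,\qquad J=\dv\pi.
\end{equation*}
For a differential form $\alpha$ and a vector $\nu$ with $|\nu|\leq1$, let $|\alpha|_\nu^2=|\alpha|^2-|\iota_\nu\alpha|^2$. If $|\nu|=1$, this is the squared norm of the restriction of $\alpha$ to $\nu^\perp$.

By the conformal change with factor $u$ we mean $\widetilde g=u^{4/(n-2)}g$, $\widetilde K=u^{2/(n-2)}K$ and $\widetilde\nu=u^{-2/(n-2)}\nu$. It gives
\begin{equation}\label{eq-conf}
u^{\frac4{n-2}}\,2\big(\widetilde\mu+\widetilde J(\widetilde\nu)\big)=2\big(\mu+J(\nu)\big)+c_nu^{-1}\big(-\Delta u+K(\nabla u,\nu)\big).
\end{equation}
After multiplication by the same power of $u$, the squared norm of a $1$-form is unchanged, that of a $q$-form gains a factor $u^{-s}$, and the norm of a $(q+1)$-form gains a factor $u^{-s/2}$.

We begin with branes. Let $g_0$ be the product of the Euclidean metric on $\R^k$ with a flat metric on $T^p$, and let $r=|x|$ for $x\in\R^k$. We write $f=O(r^{-\sigma})$ if $|\partial^jf|\leq C_jr^{-\sigma-j}$ for every $j\geq0$. By the Poincar\'e inequality on the torus, the derivatives of such an $f$ along $T^p$ decay faster than every power of $r$. Elliptic estimates near infinity are always applied on balls of radius comparable to $r$ in the universal cover.

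\begin{defn}\label{def-brane}
Let $\phi$ be a function and $F$ a $q$-form. We call $(M,g,K,\phi,F)$ \textit{brane data} if $M$ has an end $M_\infty\cong\{r\geq1\}\subset\R^k\times T^p$ whose projection to $T^p$ extends continuously to $M$, and on which
\begin{equation*}
g-g_0,\ \phi=O(r^{-\tau}),\qquad K,\ F=O(r^{-\tau-1}),\qquad \mu,\ J,\ dF=O(r^{-k-\delta})
\end{equation*}
for some $\tau>\frac{k-2}2$ and $\delta>0$.
\end{defn}

Decreasing these exponents, we assume that $\tau<k-2$, that $\tau$ is irrational, and that $\delta<\min(1,\tau,2\tau+2-k)$. The words ``near infinity'' always refer to $M_\infty$. With $e$ a parallel vector field on $T^p$, the mass, momentum and charge are
\begin{gather*}
\m=\frac1{|T^p|}\lim_{r\to\infty}\int_{S_r\times T^p}(\partial_ig_{ij}-\partial_jg_{ii})\frac{x^j}r\,dS,\\
\mom(e)=\frac2{|T^p|}\lim_{r\to\infty}\int_{S_r\times T^p}\pi(e,\partial_r)\,dS,\qquad Q=\lim_{r\to\infty}\int_{S_r\times\{y\}}F.
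\end{gather*}
The limits exist by the usual divergence argument \cite{Bartnik}, and $Q$ does not depend on $y$ by Stokes' theorem. For $p=0$, the normalisation of $\m$ is that of \cite{McC}.

\begin{defn}\label{def-EC}
Fix $a\in\R$ and let $\lambda>0$ be given by $\lambda^{-2}=a^2+\frac{(q-1)(n-q)}{n-1}$. Brane data satisfy the \textit{energy condition} if, for all $|\nu|\leq1$,
\begin{equation}\label{eq-EC}
\cC(\nu):=2\big(\mu+J(\nu)\big)-|d\phi|_\nu^2-e^{2a\phi}|F|_\nu^2-2\lambda e^{a\phi}|dF|_\nu\geq0.
\end{equation}
They are \textit{weakly complete} if there is a function $\zeta$, vanishing near infinity, such that $e^{2\zeta}g$ is complete and
\begin{equation}\label{eq-weak}
|d\zeta|^2\leq2\kappa_n(\mu-|J|),\qquad\kappa_n=\frac13+\frac1{n-1}.
\end{equation}
\end{defn}

Complete data satisfying \eqref{eq-EC} are weakly complete, with $\zeta=0$. To explain \eqref{eq-EC}, consider the Lagrangian $R-|d\phi|^2-e^{2a\phi}|\mathcal F|^2$, where the $q$-form $\mathcal F$ has magnetic part $F$ and electric part $B$. Its contribution to $2(\mu+J(\nu))$ is $e^{2a\phi}P(\nu)$, where
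\begin{equation}\label{eq-P}
P(\nu)=|F|^2+|B|^2+2\langle B,\iota_\nu F\rangle=|F|_\nu^2+|B+\iota_\nu F|^2.
\end{equation}
The dilaton contributes similarly. So \eqref{eq-EC} holds if $dF=0$ and the remaining matter obeys the dominant energy condition. Its last term admits sources whose mass is at least their charge.

The extremal branes are defined from a positive superharmonic function $H$ on a domain in $\R^k$ by $K=0$ and
\begin{equation}\label{eq-extremal}
g=H^{\frac{2\lambda^2(p+1)}{n-1}}dx^2+H^{-\frac{2\lambda^2(q-1)}{n-1}}dy^2,\qquad\phi=-a\lambda^2\log H,\qquad F=\pm\lambda*dH,
\end{equation}
where $*$ is the Hodge star of $\R^k$. Direct computation gives $\cC(0)=0$, which implies \eqref{eq-EC} as $K=0$. If $H$ is harmonic near infinity and tends to $1$, it also gives $\m=2\lambda|Q|$. The metric is complete if $H$ is smooth on $\R^k$, and also if $a=0$ and $H$ has finitely many poles.

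We turn to the Freund--Rubin vacua, for which $a=0$, $\phi=0$ and $p\geq1$. The static slice is $\Hy^{p+1}\times S^q$ with $K=0$, $B=0$ and
\begin{equation*}
g_*=g_{\Hy}+\ell^2g_{S^q},\qquad\ell=\frac{q-1}{p+1},\qquad F_*=\lambda(p+1)\,\mathrm{vol},
\end{equation*}
where $\mathrm{vol}$ is the volume form of the sphere of radius $\ell$. We have $R(g_*)=|F_*|^2$ and $s|F_*|^2=c_n(p+1)$. Let $V_0,\dots,V_{p+1}$ be the coordinate functions of the hyperboloid. In this setting we put $r=V_0$, and $f=O(r^{-\sigma})$ means that $f$ and each of its covariant derivatives is bounded by a multiple of $r^{-\sigma}$.

\begin{defn}\label{def-FR}
Let $F$ be a closed $q$-form and $B$ a $(q-1)$-form. The data $(M,g,K,F,B)$ are \textit{asymptotically Freund--Rubin} if the complement of a compact set in $M$ is identified with the complement of a compact set in $\Hy^{p+1}\times S^q$, so that
\begin{equation*}
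g=g_*+\gamma,\qquad F=F_*+dA,\qquad\gamma,\ A,\ K,\ B=O(r^{-\tau})
\end{equation*}
for some $\tau>\frac{p+1}2$, and if $\cH:=R(g)-|F|^2$ satisfies $r\cH\in L^1$. They satisfy the \textit{dominant energy condition} if, for all $|\nu|\leq1$,
\begin{equation*}
\cD(\nu):=2\big(\mu+J(\nu)\big)-P(\nu)\geq0.
\end{equation*}
\end{defn}

We may assume $\tau<p+1$, and we extend $r$ to a positive function on $M$. For $V$ in the span of $V_0,\dots,V_{p+1}$, the energy is the flux integral familiar from \cite{CH},
\begin{equation}\label{eq-energy}
\cE(V)=\lim_{R\to\infty}\int_{\{r=R\}}\big(V(\dv\gamma-d\tr\gamma)+(\tr\gamma)\,dV-\gamma(\nabla V,\cdot)\big)(\mathbf n)\,dS.
\end{equation}
Here $\mathbf n$ is the outward unit normal and all operations use $g_*$. We write $\cE_i=\cE(V_i)$. The limit exists by Proposition \ref{prop-welldef} below.

\section{The conformal reduction}
In this section we treat the case $p=0$, at which the descent ends.

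\begin{prop}\label{prop-base}
Let $p=0$ and $K=0$. If the data are weakly complete and satisfy \eqref{eq-EC}, then $\m\geq2\lambda|Q|$.
\end{prop}

We need two lemmas. The first is used to make energy conditions strict, and applies to both kinds of ends.

\begin{lem}\label{lem-super}
Let $b,P_0\geq0$ be continuous on $M$, and put $\cN v=-\Delta v-b|\nabla v|+P_0v$. Suppose $v>0$ is defined near infinity, tends to zero, and satisfies $\cN v>0$. Then there is a bounded function $w>0$ on $M$, equal to $v$ near infinity, with $\cN w>0$ everywhere.
\end{lem}
\begin{proof}
Let $\Phi$ be concave and non-decreasing, equal to the identity near $0$, and constant beyond a small positive value. Then $w_0=\Phi(v)$ extends to $M$ by a constant. We have $\cN w_0\geq0$, with strict inequality on $\{r\geq R-1\}$ for some $R$. Fix $x_0$ with $R-1<r(x_0)<R$, and a neighbourhood $U$ of $x_0$ with compact closure in this annulus.

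Cover $M\setminus\{r\geq R\}$ by the interiors of countably many smoothly embedded closed balls $D_j$, each contained in this set and centred at $x_0$. In the coordinates of $D_j$ let $\psi=1-|x|^2$, and put $w_j=-e^{-N/\psi}$, extended by zero. Then
\begin{equation*}
\cN w_j\geq e^{-N/\psi}\big(N^2\psi^{-4}|\nabla\psi|^2-C_jN\psi^{-3}\big),
\end{equation*}
which is positive in the interior of $D_j$ outside $U$ when $N$ is large. Since $\cN$ is superadditive, $w=w_0+\sum\eps_jw_j$ has the required properties if the $\eps_j>0$ decrease fast enough.
\end{proof}

\begin{cor}\label{cor-strict}
Weakly complete brane data satisfying \eqref{eq-EC} can be perturbed, with an arbitrarily small change in $\m$ and no change in $\mom$ or $Q$, so that
\begin{equation}\label{eq-strict}
\cC(\nu)\geq\eta\quad\text{for all }|\nu|\leq1,\qquad2(\mu-|J|)\geq\kappa_n^{-1}|d\zeta|^2+\eta.
\end{equation}
Here $\eta>0$ is smooth and is a constant multiple of $r^{-k-\delta}$ near infinity.
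\end{cor}
\begin{proof}
Apply Lemma \ref{lem-super} with $b=|K|$, $P_0=0$ and $v=r^{2-k}-r^{2-k-\delta}$, for which $\cN v\geq cr^{-k-\delta}$. Then use \eqref{eq-conf} with $u=1+\eps w$. As $u\geq1$, the terms involving $F$ only improve, and $e^{2\zeta}\widetilde g$ is complete.
\end{proof}

The second lemma is the positive mass theorem for weakly complete manifolds.

\begin{lem}\label{lem-PMT}
Proposition \ref{prop-base} holds when $F=0$ and $\phi=0$.
\end{lem}
\begin{proof}
Suppose $\m<0$. We may assume \eqref{eq-strict}. We first make the end conformally flat. For large $\Lambda$, put $\xi_\Lambda=\xi(r/\Lambda)$ and
\begin{equation*}
g_\Lambda=g_0+\xi_\Lambda(g-g_0),\qquad f=\xi_\Lambda R(g)+(1-\xi_\Lambda)\eta-R(g_\Lambda).
\end{equation*}
The function $f$ is supported in $\{r\geq\Lambda\}$ and bounded by $Cr^{-\tau-2}$. Solving Dirichlet problems on an exhaustion gives a solution of $-c_n\Delta_{g_\Lambda}w=f$ with $|w|\leq C\max(r,\Lambda)^{-\tau}$, since the latter function is a barrier. The metric $(1+w)^{4/(n-2)}g_\Lambda$ has scalar curvature
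\begin{equation*}
(1+w)^{-\frac{n+2}{n-2}}\big(\xi_\Lambda R(g)+(1-\xi_\Lambda)\eta+R(g_\Lambda)w\big).
\end{equation*}
On $\{\Lambda\leq r\leq2\Lambda\}$ we have $|R(g_\Lambda)w|\leq C\Lambda^{-2\tau-2}$, which is less than $\eta$ for large $\Lambda$. So \eqref{eq-weak} remains strict. The flux of $w$ through a fixed sphere tends to zero as $\Lambda\to\infty$, so the new mass is $\int f+o(1)=\m+o(1)$. We may therefore assume that
\begin{equation*}
g=(1+\alpha r^{2-k})g_0+O(r^{2-k-\delta}),\qquad\alpha<0.
\end{equation*}

Let $\hat g=e^{2\zeta}g$ and $\rho=e^{-(k-1)\zeta}$. A computation gives
\begin{equation*}
W:=R(\hat g)-2\Delta_{\hat g}\log\rho-\frac{k+1}{k+2}|d\log\rho|_{\hat g}^2=e^{-2\zeta}\big(R(g)-\kappa_k^{-1}|d\zeta|^2\big)>0.
\end{equation*}
For $k\geq4$, a special case of \cite[Theorem 1.5]{BW} says the following. If $\hat g$ is complete and has an end with the above expansion, $\rho>0$ equals $1$ near infinity, and $W$ is positive and $O(r^{-k-\delta})$, then $\alpha>0$. This is a contradiction.

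That theorem does not allow other ends when $k=3$, so in this case we use a shielding function (\cite[Lemma 3.1]{BW}, following \cite{LUY}). As $\hat g$ is complete and $W>0$, there is a domain $D\supset M_\infty$ with smooth compact boundary and with $D\setminus M_\infty$ bounded, and a function $\hat h\geq0$ on $D$, such that $\hat h$ vanishes on $M_\infty$, tends to $\infty$ at $\partial D$, and satisfies $W+\frac12\hat h^2-2|d\hat h|_{\hat g}>0$. Put $h=e^\zeta\hat h$. Since $\kappa_3=\frac56$ and $2h|d\zeta|\leq\kappa_3^{-1}|d\zeta|^2+\kappa_3h^2$, we get
\begin{equation*}
R(g)+\tfrac32h^2-2|dh|>0.
\end{equation*}
This is the dominant energy condition for $(g,-\frac12hg)$, and parallel surfaces close to $\partial D$ are outer trapped for these data. The positive energy theorem for three-dimensional data with compact outer trapped boundary \cite{LLU} gives $\m\geq0$, again a contradiction.
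\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-base}]
Let $E$ be the vector field dual to $*F$, so that $|E|=|F|$ and $|\dv E|=|dF|$. Put $X=\pm\lambda e^{a\phi}E$, with the sign chosen so that its flux at infinity is $-\lambda|Q|$. Here $\lambda^{-2}=a^2+\frac{n-2}{n-1}$, so \eqref{eq-EC} with $\nu=0$ gives
\begin{equation*}
R(g)+2\dv X-\frac{n-2}{n-1}|X|^2\geq\big(|d\phi|-|a||X|\big)^2\geq0.
\end{equation*}
This is the curvature condition of \cite{McC}. It remains to adapt the conformal factor used there to the other ends.

Exhaust $M$ by smooth domains $M_i$, each the union of $M_\infty$ and a compact set. Choose cutoff functions $\omega_j\uparrow1$, each equal to $1$ on $M_\infty$ and supported in some $M_i$, and put $\omega_\infty=1$. For $j\leq\infty$, let $\varphi_{j,i}$ solve $c_n\Delta\varphi=\omega_jR(g)\varphi$ on $M_i$, vanish on $\partial M_i$, and tend to $1$ at infinity. We have $0\leq1-\varphi_{j,i}\leq Cr^{-\tau}$ uniformly. Integrating by parts and completing the square as in \cite{McC},
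\begin{equation}\label{eq-flux}
c_n\lim_{r\to\infty}\int_{S_r}\partial_r\varphi_{\infty,i}\,dS\geq2\lambda|Q|+\int_{M_i}c_n\Big|\nabla\varphi_{\infty,i}+\frac2{c_n}X\varphi_{\infty,i}\Big|^2\geq2\lambda|Q|.
\end{equation}
As $i\to\infty$, the $\varphi_{j,i}$ increase to solutions $\varphi_j$. As $j\to\infty$, these decrease to a solution $\bar\varphi\geq\varphi_\infty$. The non-negative function $\bar\varphi-\varphi_{\infty,i}$ is a subsolution of the equation with $j=1$ and is at most $\varphi_1$ on $\partial M_i$. Hence it is at most $\varphi_1-\varphi_{1,i}$, which tends to zero, and so $\bar\varphi=\varphi_\infty$. The fluxes at infinity converge because $R(g)$ is integrable on $M_\infty$. Thus, given $\eps>0$, the inequality \eqref{eq-flux} holds for $\varphi_j$ up to an error $\eps$ when $j$ is large.

Let $v=(1-\eps)\varphi_j+\eps$ and $\widetilde g=v^{4/(n-2)}g$. Then
\begin{equation*}
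v^{\frac4{n-2}}R(\widetilde g)\geq(1-\omega_j)R(g),\qquad\m(\widetilde g)\leq\m-(1-\eps)(2\lambda|Q|-\eps).
\end{equation*}
Replace $\zeta$ by $\Phi(\zeta)$, where $0\leq\Phi'\leq1$, the function $\Phi$ vanishes on $(-\infty,\sup_{\operatorname{supp}\omega_j}\zeta]$, and $\Phi(t)-t$ is constant for large $t$. Since $v\geq\eps$, this shows that $\widetilde g$ is weakly complete. Lemma \ref{lem-PMT} gives $\m(\widetilde g)\geq0$, and we let $\eps\to0$.
\end{proof}

\section{Existence of a marginally trapped slice}
Let $p\geq1$ and fix brane data. Let $T'\subset T^p$ be a subtorus of codimension one, with unit normal $e$. Pulling back the covering $T'\times\R\to T^p$ by a smooth extension of the projection gives an infinite cyclic cover $\hat M$ of $M$, with a map $\hat M\to T'\times\R$. We denote the last component of this map by $y$, so that $e=\partial_y$ near infinity.

For a hypersurface $\Sigma$ with unit normal $\nu$ and second fundamental form $\mathrm{II}$, let $\chi=\mathrm{II}+K|_\Sigma$ and let $\theta=\tr_\Sigma\chi$ be the expansion. Boundaries carry the outward normal, and graphs over $\{y=0\}$ carry the upward normal. We put
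\begin{equation*}
\cS=-2\Delta_\Sigma+R_\Sigma-2\big(\mu+J(\nu)\big)-|\chi|^2.
\end{equation*}
We also fix a function $\psi$ on $\hat M$ which is supported where $r$ is large and equals $1+\frac12(g-g_0)(e,e)$ near infinity.

\begin{prop}\label{prop-slice}
After a change of coordinates near infinity that preserves $\m$, $\mom$ and $Q$, the following holds for every $\eps>0$. There is a set $\Omega\subset\hat M$ whose boundary consists of a smooth hypersurface with $\theta=0$ and a closed singular set $Z$ of Hausdorff dimension at most $n-8$. The boundary has locally finite area, and for large $r$ it is a graph $y=\mathrm{const}+O(r^{2-k})$.

Let $\Sigma$ be the component of the smooth part that contains this graph, and take $\psi$ to be supported over the graph. Then $\cS\psi=O(r^{-k-\delta})$, and for all $\varphi\in C_c^\infty(\Sigma)$,
\begin{equation}\label{eq-stab}
\int_\Sigma\varphi\,\cS\varphi\geq0,\qquad\int_\Sigma(\psi+\varphi)\,\cS(\psi+\varphi)\geq-|T'|\big(\mom(e)+\eps\big).
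\end{equation}
\end{prop}

A set $\Omega$ is \textit{$C$-almost minimising} if passing to a compactly supported modification $\Omega'$ lowers the perimeter by at most $C|\Omega\triangle\Omega'|$. We use the standard theory of these sets \cite{Maggi}, \cite[Appendix A]{Eichmair}. They form a compact class, and their singular sets have dimension at most $n-8$. The boundary is a $C^{1,\alpha}$ graph wherever the set is close to a half-space at a scale not exceeding a fixed multiple of $1/C$. In particular, a boundary point touched by a ball from one side is regular, and limits are attained in $C^{1,\alpha}$ near regular points.

The next lemma is the construction of Andersson and Metzger \cite{AM} and Eichmair \cite{Eichmair}. We include the proof since we need it in all dimensions, with local constants.

\begin{lem}\label{lem-Jang}
Let $(N,g)$ be a closed $n$-manifold with a symmetric $2$-tensor $K$. There is a set $\Omega\subset N$ with the properties below. In them, $D$ is any ball of radius $\varrho$ in a covering of an open subset of $N$ on which $\varrho^{-2}g$ is $C^2$-close to the Euclidean metric, and $C=C(n)$.
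\begin{enumerate}
\item[(a)] If $|K|\leq1/\varrho$ on $D$, then $\Omega$ is $C/\varrho$-almost minimising in $\frac12D$.
\item[(b)] If $K\leq-Cg/\varrho$ on $D$, then $\frac12D\subset\Omega$. If $K\geq Cg/\varrho$ on $D$, then $\frac12D\cap\Omega=\emptyset$.
\item[(c)] The regular part of $\partial\Omega$ has $\theta=0$, and $\cS\geq0$ on its compactly supported functions.
\end{enumerate}
\end{lem}
\begin{proof}
For $\eps>0$, the regularised Jang equation
\begin{equation*}
-\dv\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}+\Big(g^{ij}-\frac{u^iu^j}{1+|\nabla u|^2}\Big)K_{ij}+\eps u=0
\end{equation*}
has a smooth solution $u_\eps$, by the continuity method and the maximum principle estimates of \cite{SY81}. Touch its graph from above and below with hemispheres of radius $\varrho/4$. This shows that, on $\frac34D$ and up to an error $C/\varrho+\eps\varrho$, the function $\eps u_\eps$ lies between the infimum and the supremum of $K(v,v)-\tr K$ over $D$ and $|v|\leq1$. In case (b) we conclude that $u_\eps\to\pm\infty$. In case (a) the divergence term is bounded by $C/\varrho$. The divergence theorem, applied to the unit normal of the vertical translates of the graph, then shows that the subgraph $G_\eps\subset N\times\R$ is $C/\varrho$-almost minimising over $\frac34D$.

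A subsequence of the $G_\eps$ converges, and the downward translates of the limit decrease to a cylinder $\Omega\times\R$. So this cylinder is a limit of translates $G_{\eps_i}-(0,t_i)$ with $\eps_it_i\to0$. This proves (a) and (b).

Extend $K$ trivially to $N\times\R$. The translated graphs have expansion $-\eps_i(t+t_i)$, which tends to zero locally. By elliptic regularity they converge smoothly near regular points, and the limit has $\theta=0$. Let $L$ be the linearisation of the expansion under normal variations. Vertical translation preserves the expansion, so $L\langle\nu,\partial_t\rangle=\eps_i|\partial_t^\top|^2\geq0$ on the graphs. The argument of Galloway and Schoen \cite{GS} turns this positive supersolution into the inequality $\cS\geq0$, up to terms containing $\theta$ as a factor. Passing to the limit, and using test functions that vary slowly in $t$, we obtain (c).
\end{proof}

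\begin{proof}[Proof of Proposition \ref{prop-slice}]
\textit{Step 1: coordinates.} Let $\theta_0$ be the expansion of the level sets of $y$. Suppose $\theta_0=O(r^{-\sigma})$ with $\sigma\geq\tau+1$ irrational, as holds initially. Solve $\Delta_{\R^k}v=\bar\theta_0$ near infinity with $v=O(r^{2-\sigma})$, where $\bar\theta_0$ is the average over the torus. The level sets of $y-v(x)$ have expansion $O(r^{-\sigma-\tau})$. This change of coordinates preserves Definition \ref{def-brane}. It preserves $\m$ and $\mom$ by the usual argument \cite{Bartnik}, and $Q$ by Stokes' theorem. After finitely many such changes, $\theta_0=O(r^{-k-1})$.

\textit{Step 2: closing the end.} For large $\Lambda$, replace $(g,K)$ by $(g_0+\xi_\Lambda(g-g_0),\xi_\Lambda K)$. The new data are flat for $r\geq2\Lambda$. So we may replace $\{r\geq3\Lambda\}$ by the product of $T^p$ with the complement of a ball in $\R^k/10\Lambda\mathbb Z^k$, on which we set $r=3\Lambda$. Let $\hat N_\Lambda$ be the cyclic cover of the result, and continue to write $\theta_0$ for the expansion of the level sets of $y$. Define
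\begin{equation*}
h=\omega\,(\theta_0-\eps'\Lambda^{-k}y),\qquad\omega=1-\xi(2r/\Lambda),\qquad\eps'=\tfrac12\,10^{-k}\eps.
\end{equation*}
We look for a hypersurface with $\theta=h$, that is, with zero expansion for $K_h=K-\frac h{n-1}g$. The densities for $K_h$ are
\begin{equation}\label{eq-Kh}
2\mu_h=2\mu-2h\tr K+\tfrac n{n-1}h^2,\qquad J_h=J+dh.
\end{equation}

\textit{Step 3: barriers.} For a large fixed $R_0$ and for $r\geq R_0$, put
\begin{equation*}
\varsigma=\xi_\Lambda\Big(\frac{R_0}r\Big)^{k-1}\Big(2-\Big(\frac{R_0}r\Big)^\delta\Big),\qquad\beta(r)=\int_r^\infty\frac{\varsigma}{\sqrt{1-\varsigma^2}}.
\end{equation*}
Then $0\leq\beta\leq Cr^{2-k}$, and the graph $y=t+\beta$ becomes vertical at $r=R_0$. Its mean curvature for $g_0$ is $r^{1-k}(r^{k-1}\varsigma)'$. This equals $\delta R_0^{k-1+\delta}r^{-k-\delta}$ for $r\leq\Lambda$, and is bounded by $C\Lambda^{-k}$ for $r\geq\Lambda$. The quantity $\theta-\theta_0$ differs from it by at most $CR_0^{k-1}r^{-k-\tau}$. Since $\delta<\min(1,\tau)$, for $R_0$ large there is a $t_0$ independent of $\Lambda$ such that $\theta>h$ on this graph for all $t\geq t_0$. Likewise $\theta<h$ on $y=-t-\beta$. On the part $r\leq\Lambda/2$, where $h=0$, the graphs $y=t\pm\beta$ satisfy these inequalities for every $t$.

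Exhaust $\hat N_\Lambda$ by compact domains, the $i$th containing a neighbourhood of $\{r\geq R_0,\ |y|\leq i+3\}$, and embed each in a closed manifold by doubling. Decrease $h$ on $\{y>i\}$ and increase it on $\{y<-i\}$, by so much that Lemma \ref{lem-Jang}(b) applies where $r\geq R_0$ and $i+2\leq|y|\leq i+3$. Let $\Omega_i$ be the set which that lemma gives for $K_h$.

We slide the regions $\{r>R_0,\ t+\beta<y<i+3\}$ down from $t=i+2$. A first point of contact with $\Omega_i$ lies on the graph $y=t+\beta$, possibly at $r=R_0$. In either case the region contains a ball touching that point, so the point is regular. The maximum principle excludes it while $t\geq t_0$. The same argument applies from below. By Lemma \ref{lem-Jang}(a), a subsequence of the $\Omega_i$ converges to a set $\Omega_\Lambda\subset\hat N_\Lambda$. This set satisfies (a) and (c) for $K_h$, and over $\{r>R_0\}$ it lies between the half-spaces $\{y<\pm C\}$, with $C$ independent of $\Lambda$.

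\textit{Step 4: decay.} Apply (a) on balls of radius comparable to $r$. After rescaling, $\Omega_\Lambda$ is close to a half-space there. So for some $R_1$ independent of $\Lambda$, its boundary over $\{r\geq R_1\}$ is a graph $y=v$ with small gradient. The function $v$ satisfies a uniformly elliptic equation
\begin{equation*}
a^{ij}\partial_i\partial_jv+b^i\partial_iv=f,\qquad|b|\leq Cr^{-\tau-1},\qquad|f|\leq Cr^{-k}.
\end{equation*}
Let $t_+$ and $t_-$ be the maximum and minimum of $v$ on $\{r\geq\Lambda/4\}$. Sliding the barriers again, now with contact possible only where $h=0$, gives $t_--\beta\leq v\leq t_++\beta$. Hence $t_++C\Lambda^{2-k}-v\geq0$ on $\{r\geq\Lambda/8\}$. The Harnack inequality for this function gives $t_+-t_-\leq C\Lambda^{2-k}$. By Schauder estimates, $v-t_+=O(r^{2-k})$ uniformly in $\Lambda$.

A subsequence of the $\Omega_\Lambda$ now converges to a set $\Omega\subset\hat M$ with the stated regularity and asymptotics, and the first inequality in \eqref{eq-stab} passes to the limit.

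\textit{Step 5: stability at infinity.} Let $\psi_\Lambda$ and $\cS_\Lambda$ be defined on $\partial\Omega_\Lambda$ using the modified metric and $K_h$. Write the modified metric as $g_0+\gamma$. Derivatives along the torus are negligible, so linearising the scalar curvatures of the graph and of the ambient metric gives
\begin{equation*}
R_\Sigma-R=\Delta_{\R^k}\gamma(e,e)+O(r^{-2\tau-2})=2\Delta_\Sigma\psi_\Lambda+O(r^{-2\tau-2}).
\end{equation*}
Together with \eqref{eq-Kh}, this yields, uniformly in $\Lambda$,
\begin{equation}\label{eq-Spsi}
\cS_\Lambda\psi_\Lambda=-2\sum_{i=1}^k\partial_i\pi(e,\partial_i)+2\eps'\Lambda^{-k}\omega+O(r^{-2\tau-2}).
\end{equation}
On $\Sigma$ the same computation gives $\cS\psi=-2J(\nu)+O(r^{-2\tau-2})=O(r^{-k-\delta})$. The graph over $\{r\geq R\}$ is compact and its only boundary is at $r=R$. So \eqref{eq-Spsi} and the divergence theorem give
\begin{equation*}
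\int_{\partial\Omega_\Lambda\cap\{r\geq R\}}\psi_\Lambda\,\cS_\Lambda\psi_\Lambda\leq|T'|\big(\mom(e)+\eps\big)+o(1),
\end{equation*}
where $o(1)\to0$ as $R\to\infty$, uniformly in $\Lambda\geq2R$. Transplant $\varphi$ to $\partial\Omega_\Lambda$ by smooth convergence. Then $\psi_\Lambda+\varphi$ has compact support in the regular part, so (c) applies to it. Letting $\Lambda\to\infty$ and then $R\to\infty$ proves the second inequality in \eqref{eq-stab}.
\end{proof}

\section{The mass--charge inequality for branes}
\begin{thm}\label{thm-brane}
Let $(M,g,K,\phi,F)$ be weakly complete brane data satisfying \eqref{eq-EC}. If $p=0$, assume also that $K=0$. Then
\begin{equation*}
\m\geq2\lambda|Q|+|\mom|.
\end{equation*}
\end{thm}

For the two lemmas that follow, let $p\geq1$, assume \eqref{eq-strict}, and let $\Sigma$ be given by Proposition \ref{prop-slice}. Put $m=n-1$. For a function $f$ on $\Sigma$, we write
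\begin{equation*}
[f]=\frac2{|T'|}\lim_{r\to\infty}\int_{S_r\times T'}\partial_rf\,dS.
\end{equation*}
We exhaust $\Sigma$ by smooth domains $\Sigma_i$, each the union of the graphical end and a compact set.

\begin{lem}\label{lem-Jacobi}
There is a solution $\rho_0>0$ of $(\cS+\eta)\rho_0=0$ on $\Sigma$, with $\rho_0-\psi=O(r^{-\tau})$ and $[\rho_0-\psi]\geq-\mom(e)-\eps$.
\end{lem}
\begin{proof}
By \eqref{eq-stab}, the quadratic form of $\cS+\eta$ is at least $\int\eta\varphi^2$. Its potential is $O(r^{-\tau-2})$, so by the Hardy inequality on the end it is coercive for the Dirichlet norm on $C_c^\infty(\Sigma_i)$. Minimising $\int(\psi+\varphi)(\cS+\eta)(\psi+\varphi)$ over the completion gives a solution $\rho_i=\psi+\varphi_i$ on $\Sigma_i$. Coercivity shows that $\rho_i$ is positive and increases with $i$, and the barrier $r^{-\tau}$ gives $\varphi_i=O(r^{-\tau})$. By Green's formula, the minimum value is
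\begin{equation*}
\int_\Sigma\rho_i\,(\cS+\eta)\psi=|T'|\,[\varphi_i].
\end{equation*}
It decreases with $i$, and by \eqref{eq-stab} it is at least $\int\eta\rho_i^2-|T'|(\mom(e)+\eps)$. So the $\rho_i$ are locally bounded and converge to a positive solution $\rho_0$. The barrier estimate is then uniform, and the displayed identity passes to the limit by dominated convergence.
\end{proof}

\begin{lem}\label{lem-blowup}
There is a smooth function $w\geq\rho_0$ on $\Sigma$ such that $(\cS+\eta+3|\chi|^2)w$ is non-negative and $O(r^{-2\tau-2})$, $w-\rho_0=O(r^{-\tau})$, and $|[w-\rho_0]|\leq\eps$. Moreover, $\int w^{1/3}\,ds=\infty$ along every curve in $\Sigma$ that converges to a point of $Z$.
\end{lem}
\begin{proof}
If $Z$ is empty, take $w=\rho_0$. Otherwise $m\geq7$, and we write $Z$ as a countable union of compact sets $Z_j$. Put $\mathcal T=\cS+\eta+3|\chi|^2$. By the Gauss equation, $R_\Sigma+2|\chi|^2$ is bounded below on compact subsets of $\hat M$, and hence so is the potential of $\mathcal T$. The mean curvature of $\Sigma$ is also locally bounded. If $d$ is the distance in $\hat M$ from a point of $Z_j$ and $b=m-\frac52$, then for small $d$,
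\begin{equation*}
\Delta_\Sigma d^{-b}\leq b\,d^{-b-2}(b+2-m+Cd)\leq-\tfrac14b\,d^{-b-2}.
\end{equation*}
So for a small fixed $d_j$ we have $\mathcal T\big(\xi(d/d_j)d^{-b}\big)\geq-C_j$, uniformly in the chosen point.

The set $Z_j$ has zero $(b-4)$-dimensional measure. For each $l\geq1$, cover it by finitely many balls with centres $x_{l,i}\in Z_j$ and radii $r_{l,i}$ such that $\sum_ir_{l,i}^{b-4}\leq2^{-l}$. With $d_{l,i}$ the distance from $x_{l,i}$, put
\begin{equation*}
\Psi_j=\sum_{l,i}r_{l,i}^{b-4}\,\xi(d_{l,i}/d_j)\,d_{l,i}^{-b}.
\end{equation*}
This function is smooth on $\Sigma$, and $\mathcal T\Psi_j\geq-f_j$ for some non-negative $f_j\in C_c^\infty(\hat M)$. For large $l$ we have $\Psi_j\geq cr_{l,i}^{-4}$ where $d_{l,i}\leq2r_{l,i}$.

Solve $\mathcal Tv=f_j$ on $\Sigma_i$ with Dirichlet conditions, as in Lemma \ref{lem-Jacobi}. These solutions increase with $i$. They satisfy $\int\eta v^2\leq\int f_j^2/\eta$, which is finite because $\Sigma$ has locally finite area. They therefore converge to a solution $v_j\geq0$, with $v_j=O(r^{-\tau})$ and finite flux. Set
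\begin{equation*}
w=\rho_0+\sum_j\eps_j(\Psi_j+v_j),
\end{equation*}
where the $\eps_j>0$ decrease so fast that the series converges smoothly, also in the weighted norms, and has flux at most $\eps$.

A curve converging to a point of $Z_j$ ends in a ball of the $l$th cover, say of radius $r_l$. For large $l$, it has length at least $r_l$ inside the doubled ball. So $\int w^{1/3}ds\geq c\,r_l^{-1/3}$, which tends to infinity with $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-brane}]
We use induction on $p$, with $q$ fixed and $a$ arbitrary. The case $p=0$ is Proposition \ref{prop-base}. For $p\geq1$, we may assume \eqref{eq-strict} by Corollary \ref{cor-strict}. Define
\begin{equation*}
\rho=\rho_0^{2/3}w^{1/3},\qquad f=\log\rho,\qquad f_1=\log(w/\rho_0),\qquad g'=e^{\frac{2f}{m-1}}g_\Sigma.
\end{equation*}
In the rest of the proof, norms and Laplacians are those of $g_\Sigma$. We have
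\begin{gather*}
e^{\frac{2f}{m-1}}R(g')=R_\Sigma-2\frac{\Delta\rho}\rho+\frac m{m-1}|df|^2,\\
\frac{\Delta\rho}\rho=\frac23\frac{\Delta\rho_0}{\rho_0}+\frac13\frac{\Delta w}w-\frac29|df_1|^2.
\end{gather*}
On inserting Lemmas \ref{lem-Jacobi} and \ref{lem-blowup}, the terms in $|\chi|^2$ cancel, leaving
\begin{equation}\label{eq-Rprime}
e^{\frac{2f}{m-1}}R(g')\geq2\big(\mu+J(\nu)\big)-\eta+\frac m{m-1}|df|^2+\frac49|df_1|^2.
\end{equation}
Near infinity, $R(g')=O(r^{-k-\delta})$.

\textit{The energy condition.} Define a new coupling $a'>0$ and a new dilaton $\phi'$ by
\begin{equation*}
a'^2=a^2+\frac{(q-1)^2}{m(m-1)},\qquad a'\phi'=a\phi+\frac{q-1}{m-1}f.
\end{equation*}
The Cauchy--Schwarz inequality gives $|d\phi'|^2\leq|d\phi|^2+\frac m{m-1}|df|^2$. For $F'=F|_\Sigma$, the powers of $e^f$ cancel in
\begin{equation*}
e^{\frac{2f}{m-1}}e^{2a'\phi'}|F'|_{g'}^2=e^{2a\phi}|F'|^2,\qquad e^{\frac{2f}{m-1}}e^{a'\phi'}|dF'|_{g'}=e^{a\phi}|dF'|.
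\end{equation*}
Moreover,
\begin{equation*}
a'^2+\frac{(q-1)(m-q)}{m-1}=a^2+\frac{(q-1)(n-q)}{n-1},
\end{equation*}
so the constant $\lambda$ is unchanged. By \eqref{eq-strict} and \eqref{eq-Rprime}, the data $(\Sigma,g',0,\phi',F')$ satisfy \eqref{eq-EC} with $\nu=0$, and hence for all $|\nu|\leq1$. They are brane data with torus $T'$, since the map $\hat M\to T'$ extends the projection. Their charge is $Q$, by Stokes' theorem.

\textit{Weak completeness.} Put
\begin{equation*}
\zeta_1=\zeta-\frac f{m-1},\qquad\zeta_2=\frac13\log w-\frac f{m-1}=\Big(\frac13-\frac1{m-1}\Big)f+\frac29f_1.
\end{equation*}
Since $\kappa_m=\kappa_n+\frac1{m(m-1)}$ and $m\geq3$, the Cauchy--Schwarz inequality gives
\begin{equation*}
|d\zeta_1|^2\leq\kappa_m\Big(\kappa_n^{-1}|d\zeta|^2+\frac m{m-1}|df|^2\Big),\qquad|d\zeta_2|^2\leq\frac29\Big(|df|^2+\frac49|df_1|^2\Big).
\end{equation*}
By \eqref{eq-strict} and \eqref{eq-Rprime}, both functions satisfy \eqref{eq-weak} for $g'$. So does $\zeta'=\log(e^{\zeta_1}+e^{\zeta_2})$, whose differential is a convex combination of theirs. We have
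\begin{equation*}
e^{2\zeta'}g'=(e^\zeta+w^{1/3})^2g_\Sigma.
\end{equation*}
A divergent curve in $\Sigma$ of finite length for this metric would converge in $\hat M$, because $e^{2\zeta}g$ is complete. Its limit would lie in $Z$, contrary to Lemma \ref{lem-blowup}. So the metric is complete. As $\zeta'$ is bounded near infinity, we can make it vanish there, as in the proof of Proposition \ref{prop-base}.

\textit{The mass.} The mass integrand of $g'$ is that of $g_\Sigma$ minus $2\partial_r\rho$. The mass integrand of $g$ is that of $g_\Sigma$ minus $2\partial_r\psi$. Both statements hold up to terms whose flux tends to zero. Hence
\begin{equation*}
\m(g')=\m-[\rho_0-\psi]-\tfrac13[w-\rho_0]\leq\m+\mom(e)+2\eps.
\end{equation*}
By induction $\m(g')\geq2\lambda|Q|$. Letting $\eps\to0$ gives $\m+\mom(e)\geq2\lambda|Q|$. The unit normals $e$ of subtori are dense in the unit sphere, so the theorem follows.
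\end{proof}

\section{Proof of the main theorem}
From now on $a=0$, and we use the notation of Definition \ref{def-FR}. We first check that the energy is defined.

\begin{prop}\label{prop-welldef}
The limit \eqref{eq-energy} exists and is finite.
\end{prop}
\begin{proof}
Let $F\circ F$ be the tensor $(X,Y)\mapsto\langle\iota_XF,\iota_YF\rangle$. The formal adjoint of the linearisation of $\cH$ in the metric is
\begin{equation}\label{eq-static}
V\longmapsto\nabla^2V-(\Delta V)g-V(\Ric-F\circ F).
\end{equation}
At $(g_*,F_*)$ it annihilates each $V_i$. Writing $\mathbb U$ for the $1$-form in \eqref{eq-energy}, we get
\begin{equation}\label{eq-linH}
V\cH=\dv\mathbb U-2V\langle F_*,dA\rangle+O(r^{1-2\tau}).
\end{equation}
The second term on the right integrates to zero over each fibre $S^q$. The volume of $\{r\leq R\}$ grows like $R^p$, so the last term is integrable, as is $V\cH$ by assumption.
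\end{proof}

\begin{thm}\label{thm-FR}
Let $(M,g,K,F,B)$ be asymptotically Freund--Rubin data satisfying the dominant energy condition. Suppose $p\geq2$, or $p=1$ and $\tr K=0$. Then $\cE_0\geq(\cE_1^2+\dots+\cE_{p+1}^2)^{1/2}$.
\end{thm}

We need a lemma for each of the two constraint equations. In a conformal change we now also put $\widetilde B=u^{-2/(n-2)}B$, so that $P(\nu)$ scales like $|F|^2$. The first lemma reduces the energy condition to a linear inequality.

\begin{lem}\label{lem-linear}
Let $\bar s=s+2$. If $U=1+\bar sw>0$ and $u=U^{1/\bar s}$, then
\begin{equation*}
u^{\frac4{n-2}}\widetilde\cD(\widetilde\nu)\geq\cD(\nu)+\frac{-c_n\Delta w+sP(\nu)w}U+c_n\Big(\frac{|\nabla w|^2}{U^2}-\frac{|K||\nabla w|}U\Big).
\end{equation*}
\end{lem}
\begin{proof}
We use \eqref{eq-conf}. Here $\nabla u/u=\nabla w/U$ and $-\Delta u/u=-\Delta w/U+(\bar s-1)|\nabla w|^2/U^2$. The remaining term is $(1-u^{-s})P(\nu)$. We have $P(\nu)\geq0$, and concavity of $t\mapsto t^{s/\bar s}$ gives $1-u^{-s}\geq\frac s{\bar s}(1-U^{-1})=sw/U$.
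\end{proof}

For the second lemma, write $g_{\Hy}=z^{-2}(dz^2+dy^2)$ and $V=1/z$. Let $N_*$ be the quotient of $\Hy^{p+1}\times S^q$ by a lattice of translations in $y$. Components are taken in the orthonormal frame $z\partial_z,z\partial_{y_i}$, with index $0$ for the first vector.

\begin{lem}\label{lem-mom}
Let $p\geq2$. Let $j$ be a compactly supported $1$-form on $N_*$ with no components along $S^q$, and suppose $\int j_i\,dy=0$ on every torus $T^p$. Then $\dv\varpi=-j$ has a compactly supported symmetric solution with
\begin{equation*}
\|\varpi\|_{C^1}\leq C\|j\|_{C^2},\qquad\int V|\varpi|^2\leq C\int V\big(|j|^2+|\nabla j|^2\big),
\end{equation*}
where $C$ depends only on $p$ and $q$.
\end{lem}
\begin{proof}
We take $\varpi$ with no components along $S^q$, and treat the point of the sphere as a parameter. Summing over $i,l\geq1$,
\begin{align*}
(\dv\varpi)_i&=z\partial_z\varpi_{0i}-(p+1)\varpi_{0i}+z\partial_l\varpi_{il},\\
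(\dv\varpi)_0&=z\partial_z\varpi_{00}-p\,\varpi_{00}+z\partial_i\varpi_{0i}+\varpi_{ii}.
\end{align*}
Let $I_bf(z)=\int_1^\infty t^{-b-1}f(tz)\,dt$. Then $(z\partial_z-b)I_bf=-f$ and $z\partial_iI_b=I_{b+1}z\partial_i$. For $b>\frac{p+1}2$, the operator $I_b$ is bounded on $L^\infty$ and, by Minkowski's inequality, on $L^2(z^{-p-2}dz)$. Since $p>\frac{p+1}2$, the tensor
\begin{equation*}
\varpi_{0i}=I_{p+1}j_i,\qquad\varpi_{00}=I_p(j_0+z\partial_i\varpi_{0i}),\qquad\varpi_{il}=0
\end{equation*}
solves the equation and obeys the estimates.

This tensor vanishes for large $z$. For small $z$ it is $O(z^p)$, and $\varpi_{0i}=z^{p+1}T_i$ with $T_i$ independent of $z$ and of mean zero. Multiply it by $\vartheta=1-\xi(z/z_0)$, for small $z_0$. The resulting error is cancelled by components $\varpi_{il}$ supported in $\{z_0\leq z\leq2z_0\}$, provided that
\begin{equation*}
\varpi_{ii}=-z\vartheta'\varpi_{00},\qquad\partial_l\varpi_{il}=-\vartheta'z^{p+1}T_i.
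\end{equation*}
On a flat torus of dimension at least $2$, conformal Killing fields are parallel. So every vector field of mean zero is the divergence of a trace-free symmetric tensor, and these equations have a smooth solution. Its $C^1$ norm is $O(z_0^p)$, and it contributes $O(z_0^{p-1})$ to $\int V|\varpi|^2$. We take $z_0$ sufficiently small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-FR}]
If $\tr K=0$, then $\cH\geq|K|^2+|B|^2$. So for $p=1$ we may replace $K$ and $B$ by zero, without changing the energy. It suffices to prove $\cE(V)\geq0$ for $V=V_0-\sum v_iV_i$, where $v$ is a unit vector. In suitable half-space coordinates, $V=1/z$ and $2r=(1+z^2+|y|^2)/z$. In particular, $0<V\leq2r$.

\textit{Step 1: a margin.} Fix $\sigma$ with $p+1<\sigma<\min(2\tau,p+2)$. For $g_*$ we have
\begin{equation}\label{eq-power}
(-\Delta+p+1)r^{-\alpha}=(\alpha+1)(p+1-\alpha)r^{-\alpha}+\alpha(\alpha+1)r^{-\alpha-2}.
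\end{equation}
So Lemma \ref{lem-super} applies to $r^{-p-1}-r^{-\sigma}$, with $b=|K|$ and $P_0=\frac s{c_n}(|F|-|B|)^2$. Use a small multiple of the resulting function in Lemma \ref{lem-linear}. This changes $\cE(V)$ as little as we like, and allows us to assume that
\begin{equation}\label{eq-margin}
\cD(\nu)\geq c\,r^{-\sigma}\quad\text{on }M.
\end{equation}

\textit{Step 2: cutting off.} Let $\xi_\Lambda=\xi(r/\Lambda)$. Below, $o(1)$ refers to $\Lambda\to\infty$ and constants do not depend on $\Lambda$. Split the $1$-form $\pi(\nabla\xi_\Lambda,\cdot)$ as $j+j^S$, where $j^S$ is its part along the sphere. Replace the data by
\begin{equation*}
g_*+\xi_\Lambda\gamma,\qquad\xi_\Lambda K,\qquad F_*+d(\xi_\Lambda A),\qquad\xi_\Lambda B+|F_*|^{-2}\iota_{j^S}F_*.
\end{equation*}
The last term is chosen to cancel $j^S$ in $\cD$. The new data agree with the vacuum for $r\geq2\Lambda$. On $\{\Lambda\leq r\leq2\Lambda\}$, linearising gives
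\begin{equation*}
\cD_\Lambda(\nu)=\xi_\Lambda\cD(\nu)+f_\Lambda+2j(\nu)+O(\Lambda^{-2\tau}),\qquad f_\Lambda:=\cH_\Lambda-\xi_\Lambda\cH,
\end{equation*}
where the subscript on $\cD$ and $\cH$ refers to the new data. Both $f_\Lambda$ and $j$ are $O(\Lambda^{-\tau})$ and supported in this annulus. By \eqref{eq-linH}, $\int Vf_\Lambda=-\cE(V)+o(1)$.

\textit{Step 3: two copies in a cusp.} Form $N_*$ with the lattice $20\Lambda\mathbb Z^p$. In the quotient, the set $\{r\leq4\Lambda\}$ and its translate by $10\Lambda$ in the direction $y_1$ are embedded and disjoint. Replace the first by the corresponding piece of the data from Step 2. Replace the second by the same piece with $(K,B)$ changed to $(-K,-B)$, which preserves \eqref{eq-margin}. Call the result $N$, and let $\cB\subset N$ be the union of the two copies of $\{r\leq2\Lambda\}$. The projection to $T^p$ extends over $N$, because on each copy it lifts to $\R^p$. We extend $V$ to a positive function over the two compact cores, independently of $\Lambda$.

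The two copies of $j$ have opposite signs, so their sum satisfies the hypothesis of Lemma \ref{lem-mom}. We obtain $\varpi$ with
\begin{equation*}
\|\varpi\|_{C^1}\leq C\Lambda^{-\tau},\qquad\int V|\varpi|^2\leq C\Lambda^{p+1-2\tau}=o(1).
\end{equation*}
If $p=1$, then $j=0$ and we take $\varpi=0$. Cut off $\varpi$ near the cores by a fixed function, and add it to $\pi$. This cancels the term $2j(\nu)$. The new errors in $\cD$ are at most $C|\varpi|^2$ outside $\cB$. On $\cB$ they are at most $Cr^{-\tau}\Lambda^{-\tau}$, and
\begin{equation}\label{eq-absorb}
r^{-\tau}\Lambda^{-\tau}=o(1)\,r^{-\sigma}\quad\text{uniformly on }\cB.
\end{equation}
On each copy, let $\omega_\Lambda=\xi(r/2\Lambda)(1-\xi(2r/\Lambda))$. Put $f=f_\Lambda-\Lambda^{-\sigma}\omega_\Lambda-C|\varpi|^2$ on $N$, with $C$ large. For large $\Lambda$ we then have
\begin{equation}\label{eq-Df}
\cD(\nu)\geq f+c\,r^{-\sigma}\ \text{ on }\cB,\qquad\cD(\nu)\geq f+c_n|K|^2\ \text{ off }\cB.
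\end{equation}
The function $f$ has compact support and satisfies
\begin{equation}\label{eq-f}
|f|\leq C\Lambda^{-\tau},\qquad\int V|f|\leq C\Lambda^{p+1-\tau},\qquad\int Vf=-2\cE(V)+o(1).
\end{equation}

\textit{Step 4: opening the cusp into a brane.} Consider \eqref{eq-extremal} with $a=0$ and
\begin{equation*}
H=\eps+(\ell/|x|)^{q-1}=\eps+z^{p+1},\qquad\text{where }z=(\ell/|x|)^\ell.
\end{equation*}
For $\eps=0$ this is the cusp $N_*$. For $\eps>0$ it is a complete extremal brane, with an asymptotically flat end at $z=0$ after rescaling $x$ and $y$. Its form $F$ is $F_*$ for every $\eps$. The function $V_\eps=H^{-1/(p+1)}$ is annihilated on the brane by the operator
\begin{equation*}
\cL=-c_n\Delta+s|F|^2.
\end{equation*}

Fix a compactly supported cutoff function on $N$, equal to $1$ near $\cB$ and near the supports of $f$ and $\varpi$. Use it to interpolate between $g$ and the brane metric, and between $V$ and $V_\eps$. We keep the names $g$ and $V$ for the results. The errors are $O(\eps)$ and are confined to a compact set independent of $\eps$. Choosing $\eps$ small in terms of $\Lambda$ and lowering $f$ slightly on that set, we retain \eqref{eq-Df} and \eqref{eq-f}. We now have complete brane data on $N$ with $\m=2\lambda|Q|$. On $\cB$ we have $|\cL V|\leq Cr^{1-\tau}$, and the integral of $|\cL V|$ over the complement of $\cB$ is at most $1$.

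\textit{Step 5: restoring the energy condition.} Outside fixed neighbourhoods of the cores, $|F|^2\geq c$ on the support of $f$. Adding to the constant $1$ a small fixed function that is strictly superharmonic on these neighbourhoods, we obtain $\Upsilon$ with $\frac12\leq\Upsilon\leq2$, with $\cL\Upsilon\geq0$ on $N$, and with $\cL\Upsilon\geq c$ on the support of $f$. For large $\Lambda$, it is also a supersolution of $\cL+\bar sf$. Solving Dirichlet problems on an exhaustion gives $w$ with
\begin{equation*}
\cL w=-(1+\bar sw)f,\qquad|w|\leq C\Lambda^{-\tau}.
\end{equation*}
It has the decay of Definition \ref{def-brane} on the asymptotically flat end, by the usual power barrier. Interior estimates give $|\nabla w|\leq C\Lambda^{-\tau}$ on $\cB$.

Apply Lemma \ref{lem-linear} to $w$, noting that $U^{-1}\cL w=-f$. Off $\cB$ we have $B=0$, and the last term in the lemma is at least $-c_n|K|^2/4$. On $\cB$, the terms $|K||\nabla w|$ and $|w|\,|P(\nu)-|F|^2|$ are at most $Cr^{-\tau}\Lambda^{-\tau}$. By \eqref{eq-absorb} and \eqref{eq-Df}, we get $\widetilde\cD\geq0$ on $N$.

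By \eqref{eq-P}, the conformally changed data satisfy \eqref{eq-EC}. They are complete and have charge $Q$. Theorem \ref{thm-brane} says that their mass is at least $2\lambda|Q|$, which is the mass before the conformal change. So the outward flux of $\nabla w$ at the asymptotically flat end is non-positive. In Green's formula there is no contribution from the cusp, where $w$ and $\nabla w$ are bounded while $V$, $\nabla V$ and the area of the cross-sections tend to zero. Therefore
\begin{equation*}
0\leq\int_N(V\cL w-w\cL V)=-\int_NVf-\int_N\big(\bar sVfw+w\cL V\big).
\end{equation*}
The last integral is at most $C\Lambda^{p+1-2\tau}$ in absolute value. By \eqref{eq-f}, letting $\Lambda\to\infty$ gives $\cE(V)\geq0$.
\end{proof}

\section{Rigidity}
\begin{thm}\label{thm-rigid}
Let $p\geq1$, and let $(M,g,K,F,B)$ be asymptotically Freund--Rubin data satisfying the dominant energy condition, with $\tr K=0$ and $\cE_0=0$. Then $K=0$, $B=0$, and $(M,g,F)$ is isometric to $(\Hy^{p+1}\times S^q,g_*,\pm F_*)$.
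\end{thm}
\begin{proof}
By Theorem \ref{thm-FR}, $\cE$ vanishes identically. Since $\cH\geq|K|^2+|B|^2$, we may work with the time-symmetric data $(g,0,F,0)$, provided we show that $\cH=0$.

Let $\cL=-c_n\Delta+s|F|^2$ on $M$. For $0<\alpha<p+1$, Lemma \ref{lem-super} and \eqref{eq-power} provide a barrier. So $\cL w=f$ has a solution $w=O(r^{-\alpha})$ whenever $f=O(r^{-\alpha})$. Taking $\alpha=\tau-1$, we find for each $V$ in the span of the $V_i$ a solution $\hat V=V+O(r^{1-\tau})$ of $\cL\hat V=0$. The maximum principle gives $\hat V_0>0$ and $|\hat V_1|\leq\hat V_0$.

Let $\dot g$ be a compactly supported symmetric tensor, and let $\dot\cH$ be the corresponding variation of $\cH$. Let $\omega\geq0$ have compact support, and put $f=\dot\cH+\omega\cH$. For small $t>0$ we have $\cH(g+t\dot g)\geq tf-Ct^2$, with no error term off the support of $\dot g$. Choose $\omega_1\geq0$ with compact support, positive on the supports of $\dot g$ and $\omega$. For $\eps>0$, solve $\cL w=-f+\eps\omega_1$ with $w=O(r^{-\tau})$.

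Apply Lemma \ref{lem-linear} to the metric $g+t\dot g$ and the function $tw$. For small $t$, the result is asymptotically Freund--Rubin and has $\cH\geq0$. By \eqref{eq-energy} and Green's formula, its energy is
\begin{equation*}
-c_nt\lim_{R\to\infty}\int_{\{r=R\}}(V\partial_{\mathbf n}w-w\partial_{\mathbf n}V)\,dS=t\int_M\hat V(-f+\eps\omega_1).
\end{equation*}
By Theorem \ref{thm-FR} this is non-negative for $V=V_0$ and for $V=V_0\pm V_1$. Letting $\eps\to0$ gives $\int\hat Vf\leq0$. Taking $\dot g=0$ shows that $\cH=0$, and hence $K=0$ and $B=0$. Taking $\pm\dot g$ shows that $\hat V_0$ and $\hat V_1$ are annihilated by \eqref{eq-static}. Eliminating the Laplacian by a trace, we find a symmetric tensor $T$ such that
\begin{equation}\label{eq-Obata}
\nabla^2\hat V_0=\hat V_0T,\qquad\nabla^2\hat V_1=\hat V_1T.
\end{equation}

It follows that $Y=\hat V_0\nabla\hat V_1-\hat V_1\nabla\hat V_0$ is a Killing field. If $Y$ vanished at a point, a non-trivial linear combination of $\hat V_0$ and $\hat V_1$ would vanish to first order there. By \eqref{eq-Obata} it would vanish identically, contrary to the asymptotics. So the bounded function $\beta=\hat V_1/\hat V_0$ satisfies $Y\beta=\hat V_0^2|\nabla\beta|^2>0$, and no forward orbit of $Y$ stays in a compact set.

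We thus have isometries of $M$ that carry a given point $x$ to points $x_i\to\infty$. The pointed manifolds $(M,g,x_i)$ are all isometric to $(M,g,x)$, and they converge smoothly to $\Hy^{p+1}\times S^q$. Hence $(M,g)$ is isometric to this product.

Finally, $\cH=0$ now reads $|F|=|F_*|$. A distant fibre of the asymptotic chart has flux $|F_*|\int\mathrm{vol}$, and its volume is close to $\int\mathrm{vol}$. Its projection to the sphere factor of the product therefore has degree $\pm1$. As $F$ is closed, its flux through every sphere $\{x\}\times S^q$ is $\pm|F_*|\int\mathrm{vol}$. Together with $|F|=|F_*|$, this forces $F=\pm F_*$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACG} L. Andersson, M. Cai and G. J. Galloway, \emph{Rigidity and positivity of mass for asymptotically hyperbolic manifolds}, Ann. Henri Poincar\'e \textbf{9} (2008), 1--33.
\bibitem{AM} L. Andersson and J. Metzger, \emph{The area of horizons and the trapped region}, Comm. Math. Phys. \textbf{290} (2009), 941--972.
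\bibitem{Bartnik} R. Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. \textbf{39} (1986), 661--693.
\bibitem{BHHSZ} Y. Bi, T. Hao, S. He, Y. Shi and J. Zhu, \emph{A proof for the Riemannian positive mass theorem up to dimension 19}, arXiv:2603.02769.
\bibitem{BiZhu} Y. Bi and J. Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.
\bibitem{BW} S. Brendle and Y. Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.
\bibitem{BH} D. Brill and G. T. Horowitz, \emph{Negative energy in string theory}, Phys. Lett. B \textbf{262} (1991), 437--443.
\bibitem{CLSZ} J. Chen, P. Liu, Y. Shi and J. Zhu, \emph{Incompressible hypersurface, positive scalar curvature and positive mass theorem}, arXiv:2112.14442.
\bibitem{CD} P. T. Chru\'sciel and E. Delay, \emph{The hyperbolic positive energy theorem}, arXiv:1901.05263.
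\bibitem{CH} P. T. Chru\'sciel and M. Herzlich, \emph{The mass of asymptotically hyperbolic Riemannian manifolds}, Pacific J. Math. \textbf{212} (2003), 231--264.
\bibitem{Dai} X. Dai, \emph{A positive mass theorem for spaces with asymptotic SUSY compactification}, Comm. Math. Phys. \textbf{244} (2004), 335--345.
\bibitem{DFGHM} O. DeWolfe, D. Z. Freedman, S. S. Gubser, G. T. Horowitz and I. Mitra, \emph{Stability of $AdS_p\times M_q$ compactifications without supersymmetry}, Phys. Rev. D \textbf{65} (2002), 064033.
\bibitem{Eichmair} M. Eichmair, \emph{The Plateau problem for marginally outer trapped surfaces}, J. Differential Geom. \textbf{83} (2009), 551--583.
\bibitem{EHLS} M. Eichmair, L.-H. Huang, D. A. Lee and R. Schoen, \emph{The spacetime positive mass theorem in dimensions less than eight}, J. Eur. Math. Soc. \textbf{18} (2016), 83--121.
\bibitem{FR} P. G. O. Freund and M. A. Rubin, \emph{Dynamics of dimensional reduction}, Phys. Lett. B \textbf{97} (1980), 233--235.
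\bibitem{GS} G. J. Galloway and R. Schoen, \emph{A generalization of Hawking's black hole topology theorem to higher dimensions}, Comm. Math. Phys. \textbf{266} (2006), 571--576.
\bibitem{GHT} G. W. Gibbons, G. T. Horowitz and P. K. Townsend, \emph{Higher-dimensional resolution of dilatonic black hole singularities}, Classical Quantum Gravity \textbf{12} (1995), 297--317.
\bibitem{GH} G. W. Gibbons and C. M. Hull, \emph{A Bogomolny bound for general relativity and solitons in $N=2$ supergravity}, Phys. Lett. B \textbf{109} (1982), 190--194.
\bibitem{GHW} G. W. Gibbons, C. M. Hull and N. P. Warner, \emph{The stability of gauged supergravity}, Nuclear Phys. B \textbf{218} (1983), 173--190.
\bibitem{GMT} S. Giri, L. Martucci and A. Tomasiello, \emph{On the stability of string theory vacua}, J. High Energy Phys. (2022), no. 4, 054.
\bibitem{HSY} S. He, Y. Shi and H. Yu, \emph{Singularity removal rigidity theorems for minimal hypersurfaces in manifolds with nonnegative scalar curvature}, arXiv:2602.23705.
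\bibitem{HJM} L.-H. Huang, H. C. Jang and D. Martin, \emph{Mass rigidity for hyperbolic manifolds}, Comm. Math. Phys. \textbf{376} (2020), 2329--2349.
\bibitem{LLU} D. A. Lee, M. Lesourd and R. Unger, \emph{Density and positive mass theorems for initial data sets with boundary}, Comm. Math. Phys. \textbf{395} (2022), 643--677.
\bibitem{LUY} M. Lesourd, R. Unger and S.-T. Yau, \emph{The positive mass theorem with arbitrary ends}, J. Differential Geom. \textbf{128} (2024), 257--293.
\bibitem{Maggi} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.
\bibitem{MO} C. Mantegazza and F. Oronzio, \emph{$X$-ADM mass and $X$-positive mass theorem}, arXiv:2602.11372.
\bibitem{McC} S. McCormick, \emph{A conformal reduction for the X-ADM mass}, arXiv:2607.03629.
\bibitem{OpenAI} OpenAI, \emph{A charged reduction of the spacetime Penrose inequality in spatial dimensions at least four}, preprint, 2026, github.com/openai/math.
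\bibitem{Oronzio} F. Oronzio, \emph{Weighted decomposition of vector fields, $X$-ADM mass, and higher-dimensional mass-charge inequalities}, arXiv:2608.22395.
\bibitem{Raulot} S. Raulot, \emph{Charged parallel spinors and applications to mass--charge inequalities}, arXiv:2607.05980.
\bibitem{SY79} R. Schoen and S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. \textbf{65} (1979), 45--76.
\bibitem{SY81} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. \textbf{79} (1981), 231--260.
\bibitem{WWX} J. Wang, J. Wang and Z. Xie, \emph{$L^\infty$-metrics on tori and Schoen's conjecture}, arXiv:2606.21325.
\bibitem{Witten81} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. \textbf{80} (1981), 381--402.
\end{thebibliography}

\end{document}
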